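\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\textsc{Opt}}
\newcommand{\WEL}{\textsc{Welfare}}
\newcommand{\REV}{\textsc{Rev}}
\newcommand{\lv}[1]{\lfloor #1\rfloor}
\newcommand{\bids}{\mathbf b}
\newcommand{\vals}{\mathbf v}
\newcommand{\ws}{\mathbf w}
\newcommand{\xs}{\mathbf x}
\newcommand{\ys}{\mathbf y}
\newcommand{\zs}{\mathbf z}
\newcommand{\feas}{\mathcal X}

\begin{document}

\title{Robust Winner-Pays-Bid Auctions\\ for Every Downward-Closed Environment}
\author{Claude}
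\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Auctions in which winners pay their bids can have very inefficient equilibria when there are complementarities. For single-minded bidders and $m$ items, the best known prior-free guarantee is a $\Theta(1/\sqrt m)$ fraction of the optimal welfare, and no smoothness argument can prove more. This paper removes the dependence on the environment. Every downward-closed single-parameter environment has a prior-free winner-pays-bid auction that obtains a $1/2-\eps$ fraction of the optimal welfare in every equilibrium, for all correlated private values and all information structures. No winner-pays-bid auction improves on $1-1/e$, even for one item and many bidders. The same method gives $1/4-\eps$ of the optimal revenue under regular independent values, and $1/4-\eps$ of the optimal welfare in pay-as-bid package auctions with general valuations.
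\end{abstract}

\section{Introduction}

Many markets require that winners pay what they bid. The designer of such a market chooses only the allocation rule, and often must do so without knowing how values are distributed or what the agents know about one another. This paper asks how much welfare the designer can guarantee, in the worst case over distributions, information, and equilibria. It shows that the answer is a constant fraction of the optimum in every downward-closed environment.

Existing theory points to the opposite answer. \citet{HHT23} bound the robust efficiency of an auction by a product of two terms. \emph{Individual efficiency} accounts for incomplete information and is at least $1-1/e$ when winners pay their bids. \emph{Competitive efficiency} accounts for externalities and can be arbitrarily small. In single-minded combinatorial auctions with $m$ items it is $1/m$ for the highest-bids-win rule and $1/\sqrt m$ for a greedy rule, and by \citet{DK15} the latter is best possible up to a constant. These results suggest that complementarities are an intrinsic obstacle for the payment format.

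The standard example shows the difficulty. Each of $m$ local agents wants a different item, two global agents want all the items, and every value is $1$. When the highest bids win, there is an equilibrium in which the global agents bid $1$ and the local agents bid $0$. Together the local agents could easily outbid their rivals, but none of them can profitably do so alone. Their bids also give the auctioneer no sign that anything is wrong.

Our auction addresses this in two steps. First, it makes bids informative. A bid competes after being rounded down to a geometric grid, and the amount lost in rounding buys a slightly higher probability of service. An agent's choice of grid point depends on her beliefs. Her choice of how far above it to bid depends only on her value, which the auctioneer can therefore recover from any undominated bid. Second, the auction uses the recovered values to solve the coordination problem. When deciding whether to serve an agent, it treats every \emph{other} agent as if she had bid at least half of her value. An agent's recovered value never enters her own threshold, so the second step does not disturb the first. In the example, each local agent now competes with the support of all the others, and wins.

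We call the result the \emph{proxy mechanism}. Each agent submits one bid, her probability of winning increases with it, and she pays it if she wins. The mechanism and its variants have the following guarantees, each up to a factor arbitrarily close to $1$.
\begin{itemize}
\item In every downward-closed single-parameter environment, every equilibrium obtains $1/2$ of the optimal welfare (Theorem~\ref{thm:main}). More generally, any truthful $\alpha$-approximation mechanism yields a winner-pays-bid mechanism with robust efficiency $\alpha/2$. Values may be correlated and the information structure is arbitrary.
\item The guarantee extends to approximate equilibria. The tolerated relative error is inverse polylogarithmic in the range of values and does not depend on the environment (Theorem~\ref{thm:approx}).
\item With independent regular values, every Bayes-Nash equilibrium obtains $1/4$ of the optimal revenue (Theorem~\ref{thm:rev}). This variant uses the distributions; under monotone hazard rates it uses only their monopoly prices.
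\item For general multi-parameter valuations, there is a pay-as-bid package auction in which every equilibrium obtains $1/4$ of the optimal welfare (Theorem~\ref{thm:package}).
\end{itemize}

Three impossibility results, each covering randomized allocation rules, show how much room remains.
\begin{itemize}
\item As the number of agents grows, no winner-pays-bid mechanism for a single item guarantees more than $1-1/e$ (Theorem~\ref{thm:single}). The first-price auction is thus asymptotically optimal for one item, and the best guarantee that holds in all environments lies between $1/2$ and $1-1/e\approx0.63$. We do not close this gap.
\item Some precision in bidding is necessary. If the relative error in best response is fixed and the range of values is unrestricted, the $1/\sqrt m$ barrier holds up to a logarithm (Theorem~\ref{thm:precision}).
\item The payment format matters. With $n$ agents and correlated values, no all-pay mechanism for a single item guarantees more than $O(1/\sqrt n)$ (Theorem~\ref{thm:allpay}).
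\end{itemize}
For agents who optimize, then, the worst externalities cost the designer at most a factor $2(1-1/e)\approx1.26$ beyond what incomplete information already costs in the sale of one item.

\subsection{Related Work}

Most robust welfare bounds for auctions are proved through smoothness \citep{ST13}, which \citet{HHT14,HHT23} refine and extend to revenue. The single-item first-price auction has robust efficiency exactly $1-1/e$ for correlated values \citep{S14} and $1-1/e^2$ for independent values \citep{JL22}. For combinatorial auctions with complements, the $\Omega(1/\sqrt m)$ guarantee is due to \citet{LB10}, using the greedy algorithm of \citet{LOS02}.

The closest work is that of \citet{DK15}, who characterize the guarantees that smoothness can prove for single-parameter mechanisms. The resulting $O(1/\sqrt m)$ bound is the state of the art reported in the review of \citet{H26}. \citet[Section~4.3.3]{HHT23} explain how duplicating bidders turns it into a bad equilibrium for a natural class of rules. Our results are consistent with both statements. Smoothness constrains a mechanism at every bid profile, whereas we use only undominated bids. The duplicates in the bad equilibrium bid their values, which is strictly dominated in the proxy mechanism. Correspondingly, our guarantee does not cover coarse equilibria that use strictly dominated bids, while smoothness guarantees do.

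Other routes to efficiency use more information or select among equilibria. \citet{HT19} obtain nearly optimal winner-pays-bid mechanisms for independent values, given samples from the equilibrium bid distributions. \citet{BW86} show that, under complete information, a refinement of Nash equilibrium is efficient in the pay-as-bid package auction. Our welfare bounds need no samples, independence, or selection.

Several ingredients of the construction are borrowed. Recovering a value from the first-order condition of a bid is the method of \citet{GPV00}; here the rule is designed so that this condition does not involve beliefs. Eliciting preferences through small changes in lotteries goes back to \citet{BDM64} and to virtual implementation \citep{AM92}. The deviation to half of one's value is a standard device for correlated values \citep{LP11}. Section~\ref{sec:package} sets aside a random half of the agents and uses only their information, as do \citet{GHW01} and \citet{EFFGK19}.

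\section{Preliminaries}

There are $n$ agents, and agent $i$ has a private value $v_i\ge0$ for service. An \emph{environment} is a compact convex set $\feas\subseteq[0,1]^n$ of vectors of service probabilities. It is \emph{downward closed}: if $\xs\in\feas$ and $\mathbf 0\le\xs'\le\xs$, then $\xs'\in\feas$. The main example is the set of lotteries over a family of winner sets that is closed under subsets. After deleting agents who can never be served, we fix $\zs\in\feas$ with $z_i>0$ for all $i$. Write $\OPT(\vals)=\max_{\xs\in\feas}\sum_iv_ix_i$.

A \emph{winner-pays-bid mechanism} is a measurable rule $\xs:\R_+^n\to\feas$. Under bids $\bids$, agent $i$ has expected payment $b_ix_i(\bids)$ and utility $u_i(\bids)=(v_i-b_i)x_i(\bids)$. For a given value, one bid \emph{strictly dominates} another if it gives strictly higher utility against every $\bids_{-i}$. Play is described by a joint distribution of $(\vals,\bids)$ with $\E[\OPT(\vals)]<\infty$. Its welfare and revenue are $\WEL=\E[\sum_iv_ix_i(\bids)]$ and $\REV=\E[\sum_ib_ix_i(\bids)]$.

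\begin{definition}\label{def:eq}
For $\delta\in[0,1)$, a distribution of $(\vals,\bids)$ is a \emph{$(1-\delta)$-equilibrium} if for each $i$, almost every $(v_i,b_i)$, and every bid $d$,
\[
\E[u_i(\bids)\mid v_i,b_i]\ \ge\ (1-\delta)\,\E[u_i(d,\bids_{-i})\mid v_i,b_i].
\]
For $\delta=0$ it is an \emph{equilibrium}. It is a \emph{coarse equilibrium} if the inequality holds for $\delta=0$ with conditioning on $v_i$ alone.
\end{definition}

Equilibria include the mixed Bayes-Nash and correlated equilibria of every common-prior information structure in which agents know their own values. Every equilibrium is a coarse equilibrium, and almost surely uses no strictly dominated bid. The \emph{robust efficiency} of a mechanism is the infimum of $\WEL/\E[\OPT(\vals)]$ over all equilibria for all value distributions. When we speak of Bayes-Nash equilibrium without naming an information structure, each agent observes only her own value.

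A rule $\ys:\R_+^n\to\feas$ is \emph{monotone} if $y_i(\ws)$ is nondecreasing in $w_i$ for each $i$. These are the allocation rules of truthful mechanisms \citep{M81}. It is an \emph{$\alpha$-approximation} if $\sum_iw_iy_i(\ws)\ge\alpha\,\OPT(\ws)$ for all $\ws$. The highest-bids-win rule, with any tie-breaking, is a monotone $1$-approximation.

\section{Revealing Bids}
\label{sec:reveal}

This section constructs a class of winner-pays-bid mechanisms in which an undominated bid determines the value of the agent who placed it. The construction does not refer to the environment.

Fix $\eps\in(0,1/4]$. The \emph{levels} are $0$ and the numbers $g_k=(1+\eps)^k$ for $k\in\mathbb Z$. Throughout, $\lv b$ denotes the largest level that is at most $b$, so $b/(1+\eps)\le\lv b\le b$. The interval $[g_k,g_{k+1})$ is \emph{cell} $k$. Define
\[
A_k=1-\frac\eps2+\frac\eps2\cdot\frac{k}{1+|k|},\qquad
\eta_k=A_{k+1}-A_k=\frac{\eps}{2(1+|k|)(1+|k+1|)}.
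\]
The $A_k$ increase from $1-\eps$ to $1$. Their increments satisfy $\eta_k\le\eps/4$ and $\eta_k\le3\eta_{k+1}$. We join consecutive points $(g_k,A_k)$ by concave arcs that start vertical and end horizontal.

\begin{definition}\label{def:discount}
Write a bid in cell $k$ as $b=g_k+(g_{k+1}-g_k)s^2$ with $s\in[0,1)$. Its \emph{discount} and its \emph{revealed value} are
\begin{equation}\label{eq:psi}
\psi(b)=A_k+\eta_k(2s-s^2),\qquad
V(b)=b+\frac{g_{k+1}-g_k}{\eta_k}\cdot\frac{s}{1-s}\cdot\psi(b).
\end{equation}
Set $\psi(0)=1-\eps$ and $V(0)=0$. For a value $v$, let $f_v(b)=(v-b)\psi(b)$.
\end{definition}

The discount is continuous and strictly increasing, and lies in $[1-\eps,1)$.

\begin{lemma}\label{lem:cell}
On a cell with left endpoint $g$, the function $f_v$ has a unique maximizer. If $v\le g$, it is $g$. If $v>g$, it is the unique bid $b$ in the cell with $V(b)=v$, and $g<b<v$.
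\end{lemma}
\begin{proof}
By \eqref{eq:psi}, $V$ is continuous on the cell and increases strictly from $g$ to $\infty$. In the interior of cell $k$ we have $\psi'(b)=\eta_k(1-s)/((g_{k+1}-g_k)s)>0$. Hence $V(b)=b+\psi(b)/\psi'(b)>b$ there, and
\begin{equation}\label{eq:foc}
f_v'(b)=\psi'(b)\,(v-V(b)).
\end{equation}
Thus $f_v$ increases while $V<v$ and decreases once $V>v$.
\end{proof}

\begin{definition}
A winner-pays-bid mechanism is \emph{leveled} if $x_i(\bids)=\psi(b_i)\,Y_i(\lv{b_i},\bids_{-i})$ for each $i$, where $Y_i$ is strictly positive and nondecreasing in its first argument.
\end{definition}

In a leveled mechanism $u_i(\bids)=f_{v_i}(b_i)\,Y_i(\lv{b_i},\bids_{-i})$. Beliefs about $\bids_{-i}$ affect which cell an agent prefers. They do not affect which bid she prefers within a cell.

\begin{lemma}\label{lem:reveal}
For each $v\ge0$ there is a finite set $B(v)\subseteq[0,v]$ of bids, all with revealed value $v$, with the following property. In any leveled mechanism, every other bid of an agent with value $v$ is strictly dominated by a bid in $B(v)$.
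\end{lemma}
\begin{proof}
Take $B(0)=\{0\}$, since at value $0$ every positive bid gives negative utility. For $v>0$, let $K$ be the least positive integer with $g_{1-K}<v\eta_{-K}$. It exists because the left side decays exponentially and the right side polynomially. Let $B(v)$ consist of the maximizers of $f_v$ on the cells $k\ge-K$ with $g_k<v$. These cells include cell $1-K$. By Lemma~\ref{lem:cell}, each bid in $B(v)$ reveals $v$ and gives positive utility.

Consider $b\notin B(v)$. If $\lv b\ge v$, then $b$ gives nonpositive utility. If $g_{-K}\le\lv b<v$, then the maximizer in its cell strictly dominates it. If $b<g_{-K}$, then
\begin{equation}\label{eq:low}
f_v(g_{1-K})-f_v(b)\ \ge\ (vA_{1-K}-g_{1-K})-vA_{-K}\ =\ v\eta_{-K}-g_{1-K},
\end{equation}
which is positive. Since $Y_i$ is positive and nondecreasing, the maximizer in cell $1-K$ strictly dominates $b$.
\end{proof}

The lemma also ensures that guarantees for these mechanisms are not vacuous.

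\begin{corollary}\label{cor:exist}
A leveled mechanism has a mixed Bayes-Nash equilibrium for every finite information structure, and for all independent value distributions with finite means.
\end{corollary}
\begin{proof}
An equilibrium of the game restricted to the sets $B(v_i)$ is an equilibrium of the full game. Nash's theorem gives the first claim. For the second, \citet{B88} shows that an equilibrium exists when types are independent, action spaces are compact metric, and payoffs are measurable, integrably bounded, and continuous in actions. Take the action space $\{1,2,\dots,\infty\}$, where action $j$ selects the $\min\{j,|B(v_i)|\}$th smallest bid of $B(v_i)$. For fixed values, payoffs are locally constant in actions, and agent $i$'s payoff lies in $[0,v_i]$.
\end{proof}

\section{Welfare and Revenue Analysis}

We now use revealed values to set thresholds. Section~\ref{sec:welfare} defines the mechanism and proves the main guarantee. Sections~\ref{sec:approx} and~\ref{sec:rev} treat approximate best response and revenue, and Section~\ref{sec:lb} gives limits that apply to other mechanisms as well.

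\subsection{Robust Welfare Guarantees}
\label{sec:welfare}

\begin{definition}\label{def:proxy}
Let $\ys$ be a monotone rule. The \emph{proxy mechanism} for $\ys$ assigns each agent $j$ the weight
\[
w_j=\max\bigl\{\lv{b_j},\ \lv{V(b_j)/2}\bigr\},
\]
and serves agent $i$ with probability
\begin{equation}\label{eq:proxy}
x_i(\bids)=\psi(b_i)\,\bigl[(1-\eps)\,y_i(\lv{b_i},\ws_{-i})+\eps z_i\bigr].
\end{equation}
Winners pay their bids.
\end{definition}

The rule $\ys$ is evaluated at a different profile for each agent. The outcome is nevertheless feasible: monotonicity and $\lv{b_i}\le w_i$ give $\xs(\bids)\le(1-\eps)\ys(\ws)+\eps\zs$, and $\feas$ is convex and downward closed. The mechanism is leveled because $\ws_{-i}$ does not depend on $b_i$. When $\ys$ selects a set of winners deterministically, the mechanism can be run with $n+1$ evaluations of $\ys$.

The next lemma charges the weight of each agent selected by $\ys(\ws)$ either to her payment or to the utility she could get by bidding about half of her value. It allows an error $\gamma$ in the revealed values, for use in Section~\ref{sec:approx}.

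\begin{lemma}\label{lem:cover}
Let $\ys$ be a monotone $\alpha$-approximation and let $\gamma\in[0,1)$. Suppose $|V(b_i)-v_i|\le\gamma v_i$ for all $i$, and put $d_i=\lv{(1+\gamma)v_i/2}$. Then in the proxy mechanism,
\[
\sum\nolimits_i\bigl[b_ix_i(\bids)+u_i(d_i,\bids_{-i})\bigr]\ \ge\ (1-3\eps-3\gamma)\,\frac\alpha2\,\OPT(\vals).
\]
\end{lemma}
\begin{proof}
Both terms in the bracket are nonnegative, as $d_i\le v_i$. If $w_i=\lv{b_i}$, then \eqref{eq:proxy} gives $b_ix_i(\bids)\ge(1-\eps)^2w_iy_i(\ws)$. Otherwise $w_i=\lv{V(b_i)/2}\le d_i$. In that case monotonicity gives $x_i(d_i,\bids_{-i})\ge(1-\eps)^2y_i(\ws)$, and
\[
v_i-d_i\ge(1-\gamma)\frac{v_i}2\ge\frac{1-\gamma}{1+\gamma}\,w_i .
\]
Therefore
\begin{align*}
\sum\nolimits_i\bigl[b_ix_i(\bids)+u_i(d_i,\bids_{-i})\bigr]
&\ge(1-\eps)^2\,\frac{1-\gamma}{1+\gamma}\sum\nolimits_iw_iy_i(\ws)\\
&\ge(1-\eps)^2\,\frac{1-\gamma}{1+\gamma}\,\alpha\,\OPT(\ws)\\
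&\ge\frac{(1-\eps)^2(1-\gamma)^2}{(1+\eps)(1+\gamma)}\,\frac\alpha2\,\OPT(\vals).
\end{align*}
The first line combines the two cases. The second is the approximation guarantee of $\ys$. The third holds because $w_i\ge(1-\gamma)v_i/(2(1+\eps))$ for all $i$. The final fraction is at least $(1-\eps)^3(1-\gamma)^3\ge1-3\eps-3\gamma$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\ys$ be a monotone $\alpha$-approximation in a downward-closed environment. Every equilibrium of its proxy mechanism satisfies
\[
\WEL\ \ge\ (1-3\eps)\,\frac\alpha2\,\E[\OPT(\vals)].
\]
The same holds for every coarse equilibrium that almost surely uses no strictly dominated bid.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:reveal}, almost surely $V(b_i)=v_i$ for all $i$. The bid $d_i=\lv{v_i/2}$ depends only on $v_i$, so $\E[u_i(\bids)]\ge\E[u_i(d_i,\bids_{-i})]$. Hence
\[
\WEL=\E\Bigl[\sum\nolimits_i\bigl(b_ix_i(\bids)+u_i(\bids)\bigr)\Bigr]\ \ge\ \E\Bigl[\sum\nolimits_i\bigl(b_ix_i(\bids)+u_i(d_i,\bids_{-i})\bigr)\Bigr].
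\]
Apply Lemma~\ref{lem:cover} with $\gamma=0$.
\end{proof}

Taking $\ys$ to be the highest-bids-win rule gives the main result.

\begin{corollary}
Every downward-closed environment, including every single-minded combinatorial auction, has a winner-pays-bid mechanism with robust efficiency at least $(1-3\eps)/2$.
\end{corollary}

\begin{example}
Return to the example of the introduction with $m\ge4$. In any equilibrium every weight lies between $\lv{1/2}\ge2/5$ and $1$. Any $m-1$ local agents thus outweigh a global agent. Each local agent is served with probability at least $(1-\eps)^2$, so the welfare is at least $(1-\eps)^2m$.
\end{example}

\subsection{Approximate Best Response}
\label{sec:approx}

The incentive to bid accurately within a cell is small. This section shows that, relative to an agent's utility, it shrinks only polylogarithmically with the range of values. The mechanism is unchanged and does not need to know the range. We have not optimized the exponents.

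\begin{theorem}\label{thm:approx}
For each $H\ge1$ there is $\delta=\Omega(\eps^7/\log^4(H/\eps))$ with the following property. If all values lie in $\{0\}\cup[1/H,H]$, then every $(1-\delta)$-equilibrium of the proxy mechanism for a monotone $\alpha$-approximation has $\WEL\ge(1-7\eps)\frac\alpha2\,\E[\OPT(\vals)]$.
\end{theorem}
\begin{proof}
Let $K$ be the least positive integer with $(1+\eps)^{K-1}\ge4H(K+2)^2/\eps$, so that $K=O(\eps^{-1}\log(H/\eps))$. Put
\[
\eta=\frac{\eps}{2(K+2)^2},\qquad\delta=10^{-6}\eps\eta^2 .
\]
Then $\eta_k\ge\eta$ for $|k|\le K$, and $g_{1-K}\le\eta/(2H)$, and $g_K>H$. We show that any $(1-\delta)$-best response $b$ of an agent with value $v$ has $|V(b)-v|\le\eps v$. The proof of Theorem~\ref{thm:main} then applies with $\gamma=\eps$ and a further loss of a factor $1-\delta\ge1-\eps$.

If $v=0$, then $b=0$. Otherwise positive utility is available, so $b<v$. Since the mechanism is leveled, $f_v(b)\ge(1-\delta)f_v(b')$ whenever $\lv{b'}\ge\lv b$. As $f_v\le v$, this gives
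\begin{equation}\label{eq:gain}
f_v(b')-f_v(b)\le\delta v\qquad\text{whenever }\lv{b'}\ge\lv b .
\end{equation}

First we locate the cell of $b$. If $b<g_{-K}$, the calculation in \eqref{eq:low} shows that $b'=g_{1-K}$ gains at least $v\eta/2$, contradicting \eqref{eq:gain}. So $b$ lies in a cell $k$ with $-K\le k<K$. Write $g=g_k$ and take $b'=g_{k+2}$ in \eqref{eq:gain}:
\[
\delta v\ \ge\ (v-b)\bigl(\psi(b')-\psi(b)\bigr)-(b'-b)\psi(b')\ \ge\ (v-b)\eta_{k+1}-3\eps g\ \ge\ v\eta_{k+1}-4\eps g .
\]
Since $\delta\le\eta_{k+1}/2$ and $\eta_k\le3\eta_{k+1}$, we get $v\eta_k\le24\eps g$.

Next we bound the incentive within the cell, which has width $\eps g$. Consider a point of the cell at which $V\le(1+\eps)v$. By \eqref{eq:psi} and $\psi\ge3/4$, its parameter satisfies $s/(1-s)\le\frac53v\eta_k/(\eps g)\le40$. Thus $1-s\ge1/41$. Differentiating \eqref{eq:psi},
\[
\frac{d\psi}{ds}=2\eta_k(1-s),\qquad
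\frac{dV}{ds}=4\eps gs+\frac{\eps g\psi}{\eta_k(1-s)^2}\le\frac{2\eps g}{\eta_k(1-s)^2}.
\]
Using $g<v$, at every such point $d\psi/dV\ge\eta^2/(41^3\eps v)$.

Let $\beta$ be the maximizer of $f_v$ on the cell. By \eqref{eq:foc}, $f_v(\beta)-f_v(b)$ is the integral of $|v-V|\,d\psi$ over the interval between $b$ and $\beta$. If $|V(b)-v|>\eps v$, this integral is at least
\[
\frac{(\eps v)^2}{2}\cdot\frac{\eta^2}{41^3\eps v}>\delta v,
\]
contradicting \eqref{eq:gain}.
\end{proof}

\subsection{Revenue Analysis}
\label{sec:rev}

In this section values are independent. The distribution $F_i$ has a finite mean and a positive density on an interval. It is \emph{regular}, meaning that the virtual value $\phi_i(v)=v-(1-F_i(v))/F_i'(v)$ is nondecreasing on that interval. Let $r_i=\inf\{v:\phi_i(v)\ge0\}>0$ be the monopoly reserve. Let $\phi_i^+=\max\{\phi_i,0\}$, extended by zero outside the interval. We use two results of \citet{M81}. The optimal revenue is $\E[\OPT(\phi_1^+(v_1),\dots,\phi_n^+(v_n))]$. In any Bayes-Nash equilibrium in which the lowest types have zero utility, $\REV=\E[\sum_i\phi_i(v_i)x_i(\bids)]$.

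To add reserves, we measure the bids of agent $i$ in units of $r_i$. That is, we put $\lv b_i=r_i\lv{b/r_i}$, $\psi_i(b)=\psi(b/r_i)$, and $V_i(b)=r_iV(b/r_i)$.

\begin{definition}
Fix functions $\tau_i$ with $0\le\tau_i(v)\le v$. In the \emph{proxy mechanism with reserves}, an agent with $b_i<r_i$ has weight $0$ and is not served. Any other agent has weight $w_i=\max\{\lv{b_i}_i,\lv{\tau_i(V_i(b_i))/2}_i\}$ and is served according to \eqref{eq:proxy}, with $\psi_i$ and $\lv\cdot_i$ in place of $\psi$ and $\lv\cdot$.
\end{definition}

Feasibility and the existence of Bayes-Nash equilibria follow as before.

\begin{theorem}\label{thm:rev}
Let $\ys$ be a monotone $\alpha$-approximation. Suppose that either (a) $\tau_i=\phi_i^+$ for all $i$, or (b) $\tau_i(v)=v$ for all $i$ and all hazard rates $F_i'/(1-F_i)$ are nondecreasing. Then every Bayes-Nash equilibrium of the proxy mechanism with reserves obtains at least a $(1-3\eps)\alpha/4$ fraction of the optimal revenue.
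\end{theorem}
\begin{proof}
Ignore the null events $v_i\in\{0,r_i\}$. An agent with $v_i<r_i$ bids below $r_i$, since any other bid gives negative utility. An agent with $v_i>r_i$ can get positive utility, so she bids in $[r_i,v_i)$. By Lemma~\ref{lem:cell} her bid has $V_i(b_i)=v_i$.

Let $t_i=\tau_i(v_i)$ if $v_i>r_i$ and $t_i=0$ otherwise, and let $d_i=\lv{t_i/2}_i$. We claim that
\[
b_ix_i(\bids)+\frac{t_i}{v_i}\,u_i(d_i,\bids_{-i})\ \ge\ (1-\eps)^2\,w_iy_i(\ws).
\]
Both terms on the left are nonnegative. If $w_i=0$ or $w_i=\lv{b_i}_i$, the first term suffices. Otherwise $w_i=d_i\ge r_i$, and the second term suffices because $\frac{t_i}{v_i}(v_i-d_i)\ge t_i/2\ge w_i$. Now sum over agents, apply best response, and use $w_i\ge t_i/(2(1+\eps))$ and $t_i\ge\phi_i^+(v_i)$:
\[
\E\Bigl[\sum\nolimits_i\Bigl(b_ix_i(\bids)+\frac{t_i}{v_i}\,u_i(\bids)\Bigr)\Bigr]\ \ge\ (1-3\eps)\,\frac\alpha2\,\E\bigl[\OPT(\phi_1^+(v_1),\dots,\phi_n^+(v_n))\bigr].
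\]

It remains to bound the left side by $2\,\REV$. Only agents with $v_i>r_i$ contribute to it. In case (a), the $i$th summand is at most $(b_i+\phi_i(v_i))x_i(\bids)$ because $u_i(\bids)\le v_ix_i(\bids)$. In case (b), the summand equals $v_ix_i(\bids)$. A nondecreasing hazard rate gives $v_i-\phi_i(v_i)\le r_i\le b_i$ \citep[cf.][]{HR09}, so the same bound holds. Finally, types with $v_i\le r_i$ have zero utility, so $\E[\sum_i(b_i+\phi_i(v_i))x_i(\bids)]=2\,\REV$.
\end{proof}

\subsection{Lower Bounds}
\label{sec:lb}

The bounds in this section apply to rules that may be randomized, asymmetric, and non-monotone. Priors are specified by unnormalized weights on states. Unless they are called interim, utilities and welfare are summed against these weights.

\subsubsection{Optimality of the First-Price Auction}

The first-price auction guarantees $1-1/e$ of the optimal welfare, and \citet{S14} shows that this is tight for that auction. We extend his example to every rule. States with no high-value agent force the rule to charge roughly the competitors' value. States with no competitors then tempt the high-value agent to bid almost nothing.

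\begin{theorem}\label{thm:single}
For every single-item winner-pays-bid mechanism with $n$ agents, there is a finitely supported prior under which every Bayes-Nash equilibrium with no bids above values has
\[
\WEL\ \le\ \bigl(1-1/e+O(n^{-1/5})\bigr)\,\E[\OPT(\vals)].
\]
\end{theorem}
\begin{proof}
Let $\gamma=n^{-1/5}$, which we may assume is at most $1/2$. Let $a_i=\sup_bx_i(b,\mathbf 0)$ be the best probability of service for $i$ when all others bid $0$. If some $a_i\le1/2$, the prior in which only $i$ has a positive value proves the claim. Otherwise choose bids $b_i^0$ with $x_i(b_i^0,\mathbf 0)\ge(1-\gamma^2)a_i$. Choose the unit of money so large that every $b_i^0\le\gamma^2$.

Put $N=\lceil1/\gamma\rceil$ and $\omega=(1-\gamma)(e-1)/N$. For $j=1,\dots,N$, define $t_j$ by $t_j/(1-t_j)=j(e-1)/N$. The prior has three kinds of states.
\begin{itemize}
\item State $(i,0)$ has weight $1/a_i$. Agent $i$ has value $1$ and the others have value $0$.
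\item State $(i,j)$ has weight $\omega$. Agent $i$ has value $1$ and the others have value $t_j$.
\item State $(\emptyset,j)$ has weight $\gamma n\omega$. All agents have value $t_j$.
\end{itemize}
The optimal welfare is at least $n(1+N\omega)\ge(1-\gamma)en$. Fix an equilibrium as in the statement.

\emph{High types rarely win cheaply.} Let $q_{ij}$ be the probability, in state $(i,j)$, that agent $i$ wins with a bid of at most $t_j-\gamma^2$. When her value is $t_j$, she can draw a bid from her strategy for value $1$, submit it if it is at most $t_j-\gamma^2$, and bid $0$ otherwise. In state $(\emptyset,j)$ she faces the same bid distribution as in state $(i,j)$, so this earns at least $\gamma n\omega\cdot\gamma^2q_{ij}$. Together, the agents of value $t_j$ earn at most the weight of the states in which they appear, which is at most $2n\omega$. Hence $\sum_iq_{ij}\le2/\gamma^3=2\gamma^2n$. Writing $Q_i=\omega\sum_jq_{ij}$, we obtain $\sum_iQ_i\le4\gamma^2n$.

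\emph{High types bid little.} Let $h(b)=b/(1-b)$ for $b\le1-1/e$ and $h(b)=e-1$ for larger $b$. This function is $e^2$-Lipschitz, and $\omega\,|\{j:t_j\le b\}|\le(1-\gamma)h(b)$. Let $\beta_i\in[0,1]$ be the random bid of agent $i$ at value $1$. Apart from the wins counted in $Q_i$, she wins in state $(i,j)$ only if $t_j\le\beta_i+\gamma^2$. Her utility is therefore at most
\[
\E\bigl[(1-\beta_i)\bigl(1+(1-\gamma)h(\beta_i+\gamma^2)\bigr)\bigr]+Q_i\ \le\ 1-\gamma\,\E[\beta_i]+e^2\gamma^2+Q_i,
\]
where we used $(1-b)h(b)\le b$. Bidding $b_i^0$ would earn at least $(1-\gamma^2)^2$. It follows that $\E[\beta_i]\le10\gamma+Q_i/\gamma$, and so $\sum_i\E[\beta_i]\le14\gamma n$.

\emph{Welfare.} The states $(i,0)$ contribute at most $n$, and the states $(\emptyset,j)$ contribute $O(\gamma n)$. In the states $(i,j)$, the high types contribute at most $\sum_i\bigl(e^2(\E[\beta_i]+\gamma^2)+Q_i\bigr)=O(\gamma n)$. The low types in those states contribute at most
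\[
n\omega\sum\nolimits_jt_j\ \le\ n\int_0^{e-1}\frac{s}{1+s}\,ds+O(\gamma n)=(e-2)n+O(\gamma n).
\]
The total is at most $(e-1)n+O(\gamma n)$.
\end{proof}

\subsubsection{Necessity of Precise Bidding}

The tolerance in Theorem~\ref{thm:approx} shrinks as the range of values grows. The next theorem shows that this is not a defect of the proxy mechanism. To construct equilibria of an arbitrary rule, we need an existence assumption.

Fix a value $v$, a probability $p\in(0,1)$, and bids $\bids^0$. Consider the game in which each agent $i$ is independently \emph{active} with probability $p$. An active agent has value $v$ and chooses her bid, and a \emph{passive} agent is committed to $b_i^0$. A mechanism is \emph{well posed} if every such game has a mixed equilibrium. Leveled mechanisms are well posed by Lemma~\ref{lem:reveal}. So are all continuous rules, by applying the theorem of \citet{G52} to bids in $[0,v]$.

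\begin{theorem}\label{thm:precision}
For every prime $q$ there is a single-minded combinatorial auction with $m=q^2$ items with the following property. For every $\delta\in(0,1)$, every well-posed winner-pays-bid mechanism has a $(1-\delta)$-equilibrium that obtains only an $O\bigl(\log m/(\delta\sqrt m)\bigr)$ fraction of the optimal welfare.
\end{theorem}
\begin{proof}
The items are the points of $\mathbb F_q^2$, and there is one agent for each of the $n=q^2$ non-vertical lines. The lines form $q$ parallel classes of size $q$. A set of agents is feasible exactly when it lies within one class.

Define $a_i$ as in the previous proof. If some $a_i=0$, give only agent $i$ a positive value; then all agents bidding $0$ is an equilibrium with zero welfare. Otherwise choose $b_i^0$ with $x_i(b_i^0,\mathbf 0)\ge(1-\delta/4)a_i$. Choose $\ell>0$ with $b_i^0\le\delta\ell/4$ for all $i$, and put $M=n\ell$.

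Take an equilibrium of the game above with $v=2M$ and $p=1/q$. Let $U_i\ge0$ be the interim utility of agent $i$ when active. The number $Z$ of active agents in a class has $\E[e^Z]\le e^{e-1}$. So the maximum of these numbers over the classes has expectation at most $L=\ln q+2$. Active agents thus generate welfare at most $2ML$, which gives $\sum_iU_i\le2qML$. Some class $S$ therefore has $\sum_{i\in S}U_i\le2ML$.

Give a passive agent $i\in S$ the value $\bar v_i=M$, and put $C_i=U_i$. Give any other passive agent the value $\bar v_i=\ell$, and put $C_i=\ell$. Against the others' play in this game, no bid earns passive agent $i$ more than $C_i$. Her contribution to welfare from the bid $b_i^0$ is also at most $C_i$. For $i\in S$, both facts hold because her active type can place the same bid and $2M-b_i^0\ge M$.

The prior puts weight $1$ on this random profile. For each $i$, it also puts weight $2C_i/(\delta a_i\bar v_i)$ on a state in which $i$ has value $\bar v_i$ and bids $b_i^0$, while all others have value $0$ and bid $0$. Active agents and agents of value $0$ best respond exactly. Agent $i$ with value $\bar v_i$ earns at least $(1-\delta/4)^2\cdot2C_i/\delta$, and no deviation earns more than $(1+\delta/2)\cdot2C_i/\delta$. Since $(1-\delta/4)^2\ge(1-\delta)(1+\delta/2)$, this is a $(1-\delta)$-equilibrium.

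Its welfare is at most $2ML+(1+2/\delta)\sum_iC_i=O(ML/\delta)$, because $\sum_iC_i\le2ML+M$. Serving $S$ would give at least $qM$.
\end{proof}

\section{Beyond Single-Parameter Winner-Pays-Bid Mechanisms}

This section varies each of the two restrictions made so far. A constant guarantee survives for multi-parameter agents (Section~\ref{sec:package}). It does not survive a change to all-pay payments (Section~\ref{sec:allpay}).

\subsection{Package Auctions}
\label{sec:package}

Agent $i$ now has a finite set $O_i$ of options and a private value $v_i(o)\ge0$ for each $o\in O_i$. An assignment gives each agent one option or nothing; receiving nothing has value and weight $0$. We assume that removing an agent's option from a feasible assignment keeps it feasible, and that each option occurs in some feasible assignment. In a combinatorial auction the options are the nonempty bundles, and valuations may have arbitrary complementarities. Write $\OPT(\vals)$ for the largest total value of a feasible assignment. In a \emph{pay-as-bid} mechanism, agent $i$ submits a bid $b_i(o)$ for each option and pays her bid for the one she receives. Definition~\ref{def:eq} applies with vectors $v_i$, $b_i$, and $d$.

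Definition~\ref{def:proxy} does not extend directly, because an agent's bids and her weights may select different options. We restore feasibility by using each agent either as a bidder or as a proxy, chosen at random.

We assume a smallest unit of money: for some level $\lambda=g_k$, however small, all positive values are at least $2\lambda$. The guarantee does not depend on $\lambda$. Delete the levels strictly between $0$ and $\lambda$, so that $[0,\lambda)$ is a single cell. Define $\psi$ and $V$ on it by \eqref{eq:psi}, with an arc rising from $1-\eps$ to $A_k$. Lemma~\ref{lem:cell} holds for this cell with the same proof.

Let $\mathcal A$ be any algorithm, possibly randomized, that maps weights $w_i(o)\ge0$ to a feasible assignment of expected weight at least $\alpha\,\OPT(\ws)$. No monotonicity is required.

\begin{definition}
In the \emph{sampled proxy mechanism}, the proxy bid of agent $i$ for option $o$ is $d_i(o)=\lv{V(b_i(o))/2}$ if $b_i(o)$ is not a level, and $d_i(o)=0$ if it is.
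\begin{enumerate}
\item With probability $\eps$, choose a uniformly random pair $(i,o)$ with $o\in O_i$, tentatively assign $o$ to $i$, and go to step 4.
\item Make each agent \emph{real} or a \emph{proxy} by an independent fair coin. Set $w_i(o)=\lv{b_i(o)}$ for real agents and $w_i(o)=d_i(o)$ for proxies.
\item Tentatively assign each real agent her option in $\mathcal A(\ws)$. Proxies get nothing.
\item Confirm each tentative assignment of $o$ to $i$ with probability $\psi(b_i(o))$, and if it is confirmed charge $b_i(o)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:package}
Every equilibrium of the sampled proxy mechanism satisfies
\[
\WEL\ \ge\ (1-3\eps)\,\frac\alpha4\,\E[\OPT(\vals)].
\]
A mixed Bayes-Nash equilibrium exists for every finite information structure.
\end{theorem}
\begin{proof}
The probability $Y_{io}$ that $o$ is tentatively assigned to $i$ is positive. It depends on $b_i$ only through the vector of levels $\lv{b_i}$, since $d_i$ is used only when $i$ gets nothing. Thus
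\[
u_i(\bids)=\sum\nolimits_{o\in O_i}f_{v_i(o)}(b_i(o))\;Y_{io}(\lv{b_i},\bids_{-i}).
\]
In equilibrium, each $b_i(o)$ therefore almost surely maximizes $f_{v_i(o)}$ on its cell. By Lemma~\ref{lem:cell}, either $v_i(o)>\lv{b_i(o)}$ and $d_i(o)=\lv{v_i(o)/2}$, or $v_i(o)\le\lv{b_i(o)}$ and $d_i(o)=0$. In both cases,
\begin{equation}\label{eq:package}
v_i(o)-d_i(o)\ge d_i(o)\qquad\text{and}\qquad\frac{\lv{b_i(o)}+d_i(o)}2\ge\frac{v_i(o)}{4(1+\eps)} .
\end{equation}

Fix such $\vals$ and $\bids$, and take expectations over the coins of step 2 and of $\mathcal A$. Let $W_i$ be the weight of agent $i$'s option in $\mathcal A(\ws)$. Her expected payment is at least $(1-\eps)^2\,\E[W_i\mathbf 1\{i\text{ is real}\}]$.

Suppose she bids $d_i$ instead of $b_i$. Conditioned on her being real, the input to $\mathcal A$ then has the distribution that it previously had conditioned on her being a proxy. These two events each have probability $1/2$. The first inequality in \eqref{eq:package} gives
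\[
u_i(d_i,\bids_{-i})\ge(1-\eps)^2\,\E[W_i\mathbf 1\{i\text{ is a proxy}\}].
\]
So the payments and the deviation utilities sum to at least
\[
(1-\eps)^2\,\E\Bigl[\sum\nolimits_iW_i\Bigr]\ \ge\ (1-\eps)^2\alpha\,\E[\OPT(\ws)]\ \ge\ \frac{(1-\eps)^2}{1+\eps}\,\frac\alpha4\,\OPT(\vals).
\]
The last step evaluates $\ws$ on an assignment that is optimal for $\vals$ and uses the second inequality in \eqref{eq:package}. The deviation $d_i$ is a function of $b_i$. Taking expectations over $(\vals,\bids)$ and applying Definition~\ref{def:eq} proves the bound.

For existence, let $P=\sum_i|O_i|$. Agent $i$ receives each of her options with probability at least $\eps(1-\eps)/P$. Any bid vector with a coordinate above $P\max_ov_i(o)/(\eps(1-\eps))$ gives negative utility, so the zero vector strictly dominates it. Finitely many vectors of levels remain. For each of them, one bid vector strictly dominates all others with those levels. Nash's theorem applies to the resulting finite game.
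\end{proof}

With exact winner determination, Theorem~\ref{thm:package} gives robust efficiency at least $(1-3\eps)/4$ for general valuations, for any numbers of agents and items.

\subsection{All-Pay Mechanisms}
\label{sec:allpay}

In an all-pay mechanism, agent $i$ has utility $v_ix_i(\bids)-b_i$. An agent with a high value and a small chance of winning can then afford only a small bid, which an agent with a low value and better prospects can imitate. This rules out a constant guarantee even when the designer knows the prior.

\begin{theorem}\label{thm:allpay}
For each $n\ge5$ there is a finitely supported prior on $n$ agents such that every Bayes-Nash equilibrium of every single-item all-pay mechanism obtains at most a $16/\sqrt n$ fraction of the optimal welfare.
\end{theorem}
\begin{proof}
Put $M=2\sqrt n$ and $\ell=4/M<1$. State $i$ has weight $1$; in it agent $i$ has value $1$ and the others have value $\ell$. The \emph{low state} has weight $n$, and all values in it are $\ell$. The \emph{high state} has weight $M$, and all values in it are $1$. The optimal welfare is at least $n$.

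Let $q_i$ and $h_i$ be the equilibrium probabilities that agent $i$ wins in state $i$ and in the high state, respectively. Then $\sum_ih_i\le1$. Since she can bid $0$, her expected bid at value $1$ is at most $(q_i+Mh_i)/(M+1)\le q_i/M+h_i$.

At value $\ell$ she assigns probability $n/(2n-1)\ge1/2$ to the low state, where she faces the same bid distribution as in state $i$. Using her strategy for value $1$ therefore gives interim utility at least
\[
\ell q_i/2-q_i/M-h_i=q_i/M-h_i .
\]
The interim utilities of the $n$ low types sum to at most $\ell\cdot2n/(2n-1)\le2\ell$. Hence $\sum_iq_i\le M(2\ell+1)=8+M$. The welfare is at most $\sum_iq_i+2n\ell+M\le8+8\sqrt n\le16\sqrt n$.
\end{proof}

\begin{thebibliography}{}

\bibitem[Abreu and Matsushima, 1992]{AM92}
Abreu, D. and Matsushima, H. (1992).
Virtual implementation in iteratively undominated strategies: Complete information.
{\em Econometrica}, 60(5):993--1008.

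\bibitem[Balder, 1988]{B88}
Balder, E.~J. (1988).
Generalized equilibrium results for games with incomplete information.
{\em Mathematics of Operations Research}, 13(2):265--276.

\bibitem[Becker et~al., 1964]{BDM64}
Becker, G.~M., DeGroot, M.~H., and Marschak, J. (1964).
Measuring utility by a single-response sequential method.
{\em Behavioral Science}, 9(3):226--232.

\bibitem[Bernheim and Whinston, 1986]{BW86}
Bernheim, B.~D. and Whinston, M.~D. (1986).
Menu auctions, resource allocation, and economic influence.
{\em Quarterly Journal of Economics}, 101(1):1--31.

\bibitem[D\"utting and Kesselheim, 2015]{DK15}
D\"utting, P. and Kesselheim, T. (2015).
Algorithms against anarchy: Understanding non-truthful mechanisms.
In {\em ACM Conference on Economics and Computation}, pages 239--255.

\bibitem[Eden et~al., 2019]{EFFGK19}
Eden, A., Feldman, M., Fiat, A., Goldner, K., and Karlin, A.~R. (2019).
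Combinatorial auctions with interdependent valuations: SOS to the rescue.
In {\em ACM Conference on Economics and Computation}.

\bibitem[Glicksberg, 1952]{G52}
Glicksberg, I.~L. (1952).
A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points.
{\em Proceedings of the American Mathematical Society}, 3(1):170--174.

\bibitem[Goldberg et~al., 2001]{GHW01}
Goldberg, A.~V., Hartline, J.~D., and Wright, A. (2001).
Competitive auctions and digital goods.
In {\em ACM-SIAM Symposium on Discrete Algorithms}.

\bibitem[Guerre et~al., 2000]{GPV00}
Guerre, E., Perrigne, I., and Vuong, Q. (2000).
Optimal nonparametric estimation of first-price auctions.
{\em Econometrica}, 68(3):525--574.

\bibitem[Hartline, 2026]{H26}
Hartline, J. (2026).
Robustness in mechanism design.
arXiv:2610.01805.

\bibitem[Hartline et~al., 2014]{HHT14}
Hartline, J., Hoy, D., and Taggart, S. (2014).
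Price of anarchy for auction revenue.
In {\em ACM Conference on Economics and Computation}, pages 693--710.

\bibitem[Hartline et~al., 2023]{HHT23}
Hartline, J., Hoy, D., and Taggart, S. (2023).
Robust analysis of auction equilibria.
arXiv:2310.03702.

\bibitem[Hartline and Roughgarden, 2009]{HR09}
Hartline, J.~D. and Roughgarden, T. (2009).
Simple versus optimal mechanisms.
In {\em ACM Conference on Electronic Commerce}, pages 225--234.

\bibitem[Hartline and Taggart, 2019]{HT19}
Hartline, J. and Taggart, S. (2019).
Sample complexity for non-truthful mechanisms.
In {\em ACM Conference on Economics and Computation}. arXiv:1608.01875.

\bibitem[Jin and Lu, 2022]{JL22}
Jin, Y. and Lu, P. (2022).
First price auction is $1-1/e^2$ efficient.
In {\em IEEE Symposium on Foundations of Computer Science}, pages 179--187.

\bibitem[Lehmann et~al., 2002]{LOS02}
Lehmann, D., O'Callaghan, L.~I., and Shoham, Y. (2002).
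Truth revelation in approximately efficient combinatorial auctions.
{\em Journal of the ACM}, 49(5):577--602.

\bibitem[Lucier and Borodin, 2010]{LB10}
Lucier, B. and Borodin, A. (2010).
Price of anarchy for greedy auctions.
In {\em ACM-SIAM Symposium on Discrete Algorithms}. arXiv:0909.0892.

\bibitem[Lucier and Paes~Leme, 2011]{LP11}
Lucier, B. and Paes~Leme, R. (2011).
GSP auctions with correlated types.
In {\em ACM Conference on Electronic Commerce}.

\bibitem[Myerson, 1981]{M81}
Myerson, R. (1981).
Optimal auction design.
{\em Mathematics of Operations Research}, 6(1):58--73.

\bibitem[Syrgkanis, 2014]{S14}
Syrgkanis, V. (2014).
{\em Efficiency of Mechanisms in Complex Markets}.
PhD thesis, Cornell University.

\bibitem[Syrgkanis and Tardos, 2013]{ST13}
Syrgkanis, V. and Tardos, \'E. (2013).
Composable and efficient mechanisms.
In {\em ACM Symposium on Theory of Computing}, pages 211--220.

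\end{thebibliography}

\end{document}
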